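\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\Gex}{\operatorname{ex}\mathcal G}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newenvironment{pf}[1][Proof]{\par\noindent{\sl #1}.\ }{\ $\Box$\par\medskip}

\begin{document}

\title{\bf Mirror images and number of phases\\
in two-dimensional attractive spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
We prove that nearest-neighbor ferromagnets on the square lattice have only
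translation invariant Gibbs measures, at every temperature and for every
single-spin distribution with super-Gaussian tails. This yields the
Aizenman--Higuchi theorem for the $\varphi^4$ model, solving a problem of
Gunaratnam, Panagiotis, Panis and Severo. It also follows that the
Blume--Capel model and the symmetric Widom--Rowlinson lattice gas never have
more than three extremal Gibbs measures. The proof of invariance uses neither
a spin-flip symmetry nor any information on the pure phases.
\end{quote}

\section{Introduction}

Aizenman \cite{Aiz} and Higuchi \cite{Hig}, building on work of Russo
\cite{Rus}, showed that the Ising model on $\Z^2$ cannot sustain an
interface: all its Gibbs measures are translation invariant. Is this still
true when the spins take more than two values? For the $\varphi^4$ model the
question is Open Problem 3 of Gunaratnam, Panagiotis, Panis and Severo
\cite{GPPS}. We answer it for general real spins. As usual for unbounded
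spins we consider {\em tempered\/} Gibbs measures, which here means that the
spins almost surely grow subexponentially.

\medskip\noindent
{\bf Theorem}. {\em Consider the model on $\Z^2$ with formal Hamiltonian
$-\beta\sum_{x\sim y}\om_x\om_y$, $\beta\ge0$, and any single-spin
distribution $\varrho$ on $\R$ such that $\int e^{ca^2}\varrho(da)<\infty$
for all $c$. Every tempered Gibbs measure is invariant under all
automorphisms of $\Z^2$, and the extremal ones are totally ordered by
stochastic domination. Moreover:
\begin{itemize}
\item[\rm(a)] for the $\varphi^4$ model,
$\varrho(da)\propto e^{-ga^4-ba^2}da$ with $g>0$ and $b\in\R$, every tempered
Gibbs measure is a mixture of the plus and the minus phase;
\item[\rm(b)] for the Blume--Capel model, in which $\varrho$ is symmetric on
$\{-1,0,1\}$, there are at most three extremal Gibbs measures.
\end{itemize}}

\noindent
Theorem \ref{main} below covers general attractive pair interactions and
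vector spins, and Section \ref{ext} adds hard-core constraints.

Outside the Ising model, results on {\em all\/} Gibbs measures have been of
two kinds. At low temperatures, Dobrushin and Shlosman \cite{DS} excluded
non-periodic states for a large class of finite-spin models satisfying a
Peierls condition. Non-perturbative results rely on a planar duality or a
contour representation; they cover two-valued spins with a flip-reflection
symmetry \cite{GH} and the Potts, random-cluster and certain loop models
\cite{CDIV,GM}. For the $\varphi^4$ model, the translation invariant Gibbs
measures were classified in \cite{GPPS}, and we use that classification to
deduce (a). For the Blume--Capel and more general real-valued models, much is
known about the phase diagram and the supercritical phase \cite{GKP,GKPPS},
but as far as we know non-invariant states had not been ruled out. For the
Widom--Rowlinson gas, Higuchi and Takei \cite{HT} determined the horizontally
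invariant phases at large activity; see also \cite{Car}.

Our starting point is the proof for the Ising model given by Georgii and
Higuchi \cite{GH}. Following Russo, they compare a configuration with its
mirror image by means of FKG monotonicity alone, and obtain translations by
composing reflections. Their comparison comes from a semicircuit of plus
spins, which is a maximal boundary condition. With three or more spin values
a phase need not contain any long path of extreme spins. We therefore impose
a dominating boundary condition by hand and estimate its price. There are
three steps.
\begin{itemize}
\item[--] A boundary condition changes the free energy of a triangle of size
$n$ by $O(n)$. Its effect on a typical one of the $n$ rows is thus bounded,
however slowly correlations decay.
\item[--] By the FKG inequality, the row just inside a suitable diamond and
its mirror image just outside then have overlapping laws. So the four sides
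of the diamond can be pushed outwards at bounded cost.
\item[--] The four quarters of the diamond follow their sides, and the gaps
which open along the axes are filled with reflected rows. This again has
bounded cost, and each quarter has now been translated by $(\pm1,\pm1)$.
\end{itemize}
Once periodicity is known, percolation in a duplicated system orders the
phases, as in \cite{Aiz,GH} and in Sheffield's work on random surfaces
\cite{She}.

Some further ideas are borrowed. That extremal states separated by a bounded
cost must coincide is the principle of Bricmont, Lebowitz and Pfister
\cite{BLP}. Adding up one-step entropy losses is a familiar device for
reversible Markov chains, see e.g.\ \cite{Mic}, and the splitting into
quarters is the one behind Baxter's corner transfer matrices \cite{Bax}.

\section{Set-up and basic facts}\label{facts}

The spins take values in a closed set $S\subset\R^k$ which is stable under
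the coordinatewise operations $\vee$ and $\wedge$. We write $|a|$ for the
maximum norm of $a\in S$, and $\|x\|=|x_1|+|x_2|$ for $x\in\Z^2$. A function
$h\ge0$ is {\em log-supermodular\/} if $h(a\vee b)h(a\wedge b)\ge h(a)h(b)$.
A model consists of a probability measure $\lambda$ on $S$ and a measurable
edge weight $w:S^2\to(0,1]$. We assume:
\begin{itemize}
\item[(H1)] $w(a,b)=w(b,a)$;
\item[(H2)] $w$ is log-supermodular on $S^2$, and $\lambda$ has a
log-supermodular density with respect to a product of $k$ $\si$-finite
measures on $\R$ (this is automatic if $k=1$);
\item[(H3)] $-\log w(a,b)\le\kappa\,(1+|a|^2+|b|^2)$ for some $\kappa$, and
$\int e^{c|a|^2}\lambda(da)<\infty$ for all $c$.
\end{itemize}
The models of the introduction correspond to $w(a,b)=e^{-\beta(a-b)^2/2}$ and
$\lambda(da)\propto e^{2\beta a^2}\varrho(da)$. All densities below refer to
powers of $\lambda$. The constants $0<c,C<\infty$ depend only on the model
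and may change from line to line. We use the following notions and facts.

\smallskip
$\bullet$ {\em Gibbs distributions.} For finite $\La\subset\Z^2$ with outer
boundary $\partial\La$, the Gibbs distribution $\mu_\La^\om$ has density
$Z_\La(\om)^{-1}\prod w(\si_x,\si_y)$. The product runs over the edges
meeting $\La$, and $\si=\om$ off $\La$. Keeping only the edges inside $\La$
gives the free distribution, with partition function $Z_\La^\circ$.

$\bullet$ {\em Gibbs measures.} $\G$ is the set of Gibbs measures which are
tempered, in that $\log(1+|\om_x|)=o(\|x\|)$ almost surely. As this is a tail
event, each $\mu\in\G$ is a mixture of elements of $\Gex$, the set of
tempered extremal Gibbs measures. These are tail trivial, mutually singular,
and local limits of Gibbs distributions; see Chapter 7 of \cite{Geo}.

$\bullet$ {\em The FKG inequality.} Log-supermodularity is preserved under
products and under integrating out spins with respect to $\lambda$. Under a
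log-supermodular density, increasing functions are positively correlated; see
\cite{KR} for both facts. Consequently $\mu_\La^\om$ increases with $\om$ in
the stochastic order $\preceq$, and each $\mu\in\Gex$ has positive
correlations.

$\bullet$ {\em The affinity\/} $\Aff(P,Q)=\int\sqrt{dP\,dQ}$. It does not
decrease if $P$ and $Q$ are replaced by their images under a common map. By
Jensen's inequality, $\Aff(P,Q)\ge e^{-H(P|Q)/2}$, where $H$ denotes relative
entropy.

\smallskip
Our general result reads as follows.

\begin{thm}\label{main}
Assume {\rm(H1)--(H3)}. Then every $\mu\in\G$ is invariant under translation
by all $x\in\Z^2$ with $x_1+x_2$ even. If $k=1$, every $\mu\in\G$ is
invariant under all automorphisms of $\Z^2$, and $\Gex$ is totally ordered by
$\preceq$.
\end{thm}

We need two preparatory lemmas. The first is trivial for bounded spins; in
general it is a variant of the superstability estimates of \cite{LP}.

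\begin{lem}{\bf(Domination lemma)}\label{dom}
There is a random field $Y_x\ge\min_{a\in S}|a|$, $x\in\Z^2$, with
automorphism invariant law and $\E Y_0^2<\infty$, such that the following
holds. Under any $\mu_\La^\om$, the family $(|\si_x|)_{x\in\La}$ is
stochastically dominated by
\begin{equation}\label{Yu}
Y_x+2\sum_{y\in\partial\La}2^{-\|x-y\|}|\om_y|\,,\qquad x\in\La.
\end{equation}
The same is true under $\mu\in\G$, conditionally on the spins off $\La$, when
$\La$ has finite complement. Under a free distribution it is true without the
sum.
\end{lem}

\begin{pf}
Consider one site $x$ and put $m=\frac18\sum_{y\sim x}|\om_y|$. Jensen's
inequality and (H3) give $Z_{\{x\}}(\om)\ge e^{-C(1+m^2)}$. Since $w\le1$,
for $u\ge0$ we get
\[
\mu_{\{x\}}^\om(|\si_x|>m+u)\le e^{C(1+m^2)}\,\lambda(|a|>m+u)\le C'e^{-Cu^2}.
\]
So $|\si_x|-m$ is dominated by a fixed square integrable variable
$X\ge\min_S|a|$.

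Let $\si^{(n)}$ have law $\mu_\La^\om$. For $j=n-1,\dots,0$, obtain
$\si^{(j)}$ from $\si^{(j+1)}$ by resampling the sites of $\La$ which have
the parity of $j$. This preserves the law. Using quantile couplings, it can
be done in such a way that
$|\si^{(j)}_x|\le X_{x,j}+\frac18\sum_{y\sim x}|\si^{(j+1)}_y|$ at the
resampled sites, with independent copies $X_{x,j}$ of $X$. Put
\[
Y_x=\sum_{j\ge0}8^{-j}\sum_{x=x_0\sim x_1\sim\dots\sim x_j}
(X_{x_j,j}+X_{x_j,j+1})\,.
\]
There are $4^j$ walks of length $j$, so $Y_x$ is square integrable. By
iteration, $|\si^{(0)}_x|$ is at most (\ref{Yu}) plus
$2^{1-n}\max_\La|\si^{(n)}|$. Now let $n\to\infty$. The free case is the
same. If $\La$ has finite complement, apply the result to
$\La\cap[-n,n]^2$; the contribution of the remote boundary tends to $0$
almost surely by temperedness.
\end{pf}

In particular, the spins have second moments at most $C$ under every
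$\mu\in\G$ and every free distribution. By (H3),
\begin{equation}\label{edge}
0\le-\E\log w(a,b)\le C
\end{equation}
for any two random spins $a,b$ with second moments at most $C$.

For rows $s,t\in S^L$ we write $v(s)=\prod_{j<L}w(s_j,s_{j+1})$ and
$w(s,t)=\prod_{j\le L}w(s_j,t_j)$. The horizontal and the diagonal transfer
kernel are
\[
T_L(s,t)=\sqrt{v(s)}\;w(s,t)\sqrt{v(t)}\,,\qquad
K_L(s,t)=w(s,t)\prod_{j<L}w(s_{j+1},t_j)\,.
\]
We regard them as operators on $L^2(\lambda^L)$. From now until the end of
Section \ref{per} we fix some $\mu\in\G$ and set $\Phi(\La)=\mu(\log Z_\La)$.

\begin{lem}{\bf(Free energy lemma)}\label{free}
There is a number $f$, depending only on the model, such that
\begin{itemize}
\item[\rm(a)] $|\Phi(\La)-f|\La||\le C|\partial\La|$ whenever $\Z^2$ can be
tiled by images of $\La$ under automorphisms;
\item[\rm(b)] $\|T_L\|\le Ce^{fL}$ and $\|K_L\|\le Ce^{fL}$ for all $L$;
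\item[\rm(c)] $\Phi(\La\cup\{x\})\le\Phi(\La)$ for all finite $\La$ and
$x\notin\La$.
\end{itemize}
\end{lem}

\begin{pf}
Cutting a finite set into pieces increases $\log Z^\circ$, because $w\le1$.
By Jensen's inequality and (\ref{edge}), the increase is at most $C$ per cut
edge. Let $f=\limsup_n|V_n|^{-1}\log Z^\circ_{V_n}$ for $V_n=[-n,n]^2$.
Cutting $V_n$ into copies of a tile $\La$ and $O(n)$ singletons, we find
\begin{equation}\label{tile}
\big|\log Z^\circ_\La-f|\La|\big|\le C|\partial\La|\,.
\end{equation}
In the same way
$\log Z_\La^\circ-C|\partial\La|\le\Phi(\La)\le\log Z_\La^\circ$, which
proves (a).

Next, $\|T_L\|^{2m}\le\operatorname{tr}T_L^{2m}$. This trace is a partition
function on a cylinder. Dropping the edges which close the cylinder, we bound
it by $Z^\circ_\La$ for an $L\times2m$ rectangle $\La$. Likewise
$\|K_L\|^{2m}\le\operatorname{tr}(K_L^*K_L)^m\le Z_\La^\circ$ for
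$\La=\{1\le x_1-x_2\le2L,\ 1\le x_1+x_2\le2m\}$. Both sets are tiles with
$2mL$ sites and $|\partial\La|\le C(L+m)$. So (b) follows from (\ref{tile})
as $m\to\infty$.

Finally, the conditional density of $\om_x$ given the spins off
$\La\cup\{x\}$ is at most $Z_\La/Z_{\La\cup\{x\}}$. The mean of its logarithm
is an averaged relative entropy and thus nonnegative. This gives (c).
\end{pf}

\section{Rows of bounded cost}\label{rows}

In this section we find large diamonds whose sides and axes feel distant
spins only through a bounded entropy.

A {\em triangle of size\/} $L$ is an image under an automorphism of
\[
\De_L=\{x:\ x_1,x_2\ge1,\ x_1+x_2\le L+1\}\,.
\]
The boundary of $\De_L$ consists of the {\em legs\/}
$\{(j,0),(0,j):1\le j\le L\}$ and the {\em base\/}
$\{(j,L+2-j):1\le j\le L+1\}$. The sites of $\De_L$ adjacent to the base form
its {\em diagonal row}. Two triangles of size $L$ make up a rectangle, so
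Lemma \ref{free}(a) shows that
\begin{equation}\label{Psi}
\Psi(\De):=\Phi(\De)-f|\De|\quad\text{satisfies}\quad|\Psi(\De)|\le CL\,.
\end{equation}

Given the spins on the base of a triangle $\De$ and a configuration $a$ on
its legs, let $P_a$ be the density of the diagonal row under the Gibbs
distribution in $\De$. We want to measure the effect of raising the spins on
the legs. For $m\ge\min_S|a|$ let $\tp(m)$ be the largest element of the
compact lattice $\{a\in S:|a|\le m\}$. Let $\hat Y_x=Y_x+E_x$, where the
$E_x$ are i.i.d.\ standard exponential variables independent of $Y$. Let
$\om$ have law $\mu$, independently of $\hat Y$. Put
$\hat\om_x=\om_x\vee\tp(\hat Y_x)$ on the legs and $\hat\om=\om$ elsewhere,
and define
\[
\alpha(\De)=\E\,H(P_\om|P_{\hat\om})\,.
\]

A {\em diamond\/} is given by a center $z\in\Z^2$ and a radius $r>10$. In
coordinates with origin at $z$ we consider
\begin{itemize}
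\item[--] the sets $D_h=\{\|x\|\le h\}$ and the rings $R_h=\{\|x\|=h\}$; note
that edges only join consecutive rings;
\item[--] the triangle $G_1=\De_{r-2}$, whose base lies in $R_r$, and its
image $G_1^*$ under the reflection $x\mapsto(r-x_2,r-x_1)$, which fixes that
base pointwise;
\item[--] the triangle $F_1=\De_L$ with $L=r-3$, its horizontal leg
$I_1=\{(j,0):1\le j\le L\}$, and its bottom row $J_1=I_1+(0,1)$.
\end{itemize}
Successive counterclockwise quarter turns about $z$ define
$G_i,G_i^*,F_i,I_i,J_i$ for $i=2,3,4$. Thus $I_1$ lies between $F_1$ and
$F_4$. The set $N=D_{r-1}\setminus\bigcup_iF_i$ consists of the ring
$R_{r-1}$ and the two axes inside it.

Let $p_i(s,t)$ be the conditional density of $(\om_{I_i},\om_{J_i})$ under
$\mu$, given the spins in $N\setminus I_i$. We write $p_i(s)$, $p_i(t)$,
$p_i(t|s)$ and $p_i(s|t)$ for its marginal and conditional densities, and set
\[
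\xi_i(s,t)=\frac{e^{-fL}\,T_L(s,t)}{\sqrt{p_i(t|s)\,p_i(s|t)}}\,,\qquad
\xi_i=\xi_i(\om_{I_i},\om_{J_i})\,.
\]

\begin{lem}{\bf(Good diamonds)}\label{good}
For every $n\ge1$ there is a diamond with $-2n<z_1,z_2\le-n$ and
$10n<r\le11n$ such that, for $i=1,\dots,4$,
\[
\alpha(G_i)+\alpha(G_i^*)+\mu(|\log\xi_i|)\le C\,.
\]
\end{lem}

\begin{pf}
All terms are nonnegative, so it suffices to bound their averages over the
$n^3$ admissible pairs $(z,r)$. We do this for $i=1$. We will use that a
difference
\begin{equation}\label{tele}
Q(z,r)-Q(z+e,r-1)\,,\qquad\text{with }e\in\{-1,0,1\}^2\text{ and }|Q|\le Cn,
\end{equation}
has average at most $C$ in modulus, because all but $O(n^2)$ terms of its sum
cancel.

{\em Step 1.} For a triangle $\De$ of size $\ell$ let
$\Theta(\De)=\E\,H(\mu_\De^\om|\mu_\De^{\hat\om})$. Since $w\le1$,
\[
0\le\Theta(\De)\le-\sum\E\log w(\om_x,\hat\om_y)+\log Z_\De^\circ-\Phi(\De)
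\le C\ell\,,
\]
where the sum runs over the edges from $x\in\De$ to a site $y$ of the legs.
Removing the diagonal row from $\De$ leaves a triangle $\De'$. The base of
$\De'$ is this row, and its legs are contained in those of $\De$. The chain
rule for relative entropy and the Gibbs property of $\mu$ therefore give
\[
\alpha(\De)=\Theta(\De)-\Theta(\De')\,.
\]
This has the form (\ref{tele}), with $e=0$ for $G_1$ and $e=(1,1)$ for
$G_1^*$.

{\em Step 2.} By Lemma \ref{free}(b), the conditional mean of $\xi_1$ given
the spins in $N\setminus I_1$ is
\[
e^{-fL}\int T_L(s,t)\sqrt{p_1(s)}\sqrt{p_1(t)}\ \le\ e^{-fL}\|T_L\|\ \le\ C\,.
\]
As $|\log\xi_1|\le2\xi_1-\log\xi_1$, it remains to bound the average of
$\mu(\log\xi_1)$ from below.

The boundary of $F_1$ lies in $N$, and that of $F_4\cup I_1$ lies in
$(N\setminus I_1)\cup J_1$. We use the Gibbs property in these two regions
and drop the weights of the edges at the ends of the rows. For
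$(s,t)=(\om_{I_1},\om_{J_1})$ this gives
\[
p_1(t|s)\le w(s,t)\,v(t)\,\frac{Z_{F_1\setminus J_1}(\om)}{Z_{F_1}(\om)}\,,
\qquad
p_1(s|t)\le w(s,t)\,v(s)\,\frac{Z_{F_4}(\om)}{Z_{F_4\cup I_1}(\om)}\,.
\]
Now $F_1\setminus J_1$ is a triangle of size $L-1$, and
$F_4^+=F_4\cup I_1\cup\{(L+1,0)\}$ is one of size $L+1$. By Lemma
\ref{free}(c) we have $\Phi(F_4\cup I_1)\ge\Phi(F_4^+)$. Hence
\[
2\mu(\log\xi_1)\ge\big[\Psi(F_1)-\Psi(F_1\setminus J_1)\big]
+\big[\Psi(F_4^+)-\Psi(F_4)\big]+f\,.
\]
In view of (\ref{Psi}), the two brackets have the form (\ref{tele}), with
$e=(0,1)$ and $e=(0,-1)$.
\end{pf}

A diamond with the property of Lemma \ref{good} will be called {\em good}.

\section{Comparison with the mirror image}\label{mirr}

Fix a good diamond. Let
\[
A=\{x\in R_{r-1}:|x_1|,|x_2|\ge2\}\,,\qquad
A^*=\{x\in R_{r+1}:|x_1|,|x_2|\ge3\}\,.
\]
These sets consist of the diagonal rows of the $G_i$, resp.\ the $G_i^*$,
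without their end sites. We identify $A$ with $A^*$ by reflecting each of the
four pieces in the adjacent side of $R_r$. On the piece in the first quadrant
this reflection acts as the translation by $(1,1)$, and similarly in the
other quadrants. Let $m$ and $m^*$ be the densities of $(\om_{R_r},\om_A)$
and $(\om_{R_r},\om_{A^*})$ under $\mu$. They are now functions on the same
space.

The next lemma is the only part of the proof of periodicity which uses (H2).

\begin{lem}{\bf(Mirror lemma)}\label{mirror}
$\Aff(m,m^*)\ge c$.
\end{lem}

\begin{pf}
{\em Step 1.} Consider one triangle, with fixed spins on its base. Before
normalization, $P_a(t)$ is log-supermodular in $(a,t)$. So each $P_b$
satisfies the FKG inequality, and $P_a/P_b$ is decreasing if $a\le b$. For
$a,a^*\le b$ we apply the FKG inequality under $P_b$ to $\sqrt{P_a/P_b}$ and
$\sqrt{P_{a^*}/P_b}$. This yields
\begin{equation}\label{tri}
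\Aff(P_a,P_{a^*})\ge\Aff(P_a,P_b)\Aff(P_{a^*},P_b)
\ge e^{-[H(P_a|P_b)+H(P_{a^*}|P_b)]/2}\,.
\end{equation}
For $a\le b\le b'$, the inequalities of Jensen and FKG show that
\begin{equation}\label{mon}
H(P_a|P_b)-H(P_a|P_{b'})=\int P_a\log\frac{P_{b'}}{P_b}
\le\log\int\frac{P_a}{P_b}\,\frac{P_{b'}}{P_b}\,P_b\le0\,.
\end{equation}

{\em Step 2.} No edge joins two of the eight triangles $G_i,G_i^*$. They are
therefore independent given all other spins. Let $a_i$ be the configuration
on the legs of $G_i$, and $a_i^*$ the mirror image of the configuration on
the legs of $G_i^*$. The diagonal row of $G_i$ has conditional density
$P_{a_i}$. By (H1), the mirror image of the diagonal row of $G_i^*$ has
conditional density $P_{a_i^*}$, with the same spins on the base. Put
\[
H_i=H(P_{a_i}|P_{a_i\vee a_i^*})\,,\qquad
H_i^*=H(P_{a_i^*}|P_{a_i\vee a_i^*})\,.
\]
The affinity does not decrease when we pass to marginals, so (\ref{tri})
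implies
\[
\Aff(m,m^*)\ge\mu\Big(\prod_i\Aff(P_{a_i},P_{a_i^*})\Big)
\ge\mu\Big(e^{-\sum_i(H_i+H_i^*)/2}\Big)\,.
\]
It thus suffices to show that the $H_i$ and $H_i^*$ are tight, uniformly over
all good diamonds.

{\em Step 3.} To treat $H_i$ we condition on the spins in $D_r$. These
determine $a_i$ and the spins on the base. For $x$ in the legs of $G_i$, with
mirror image $x^*$, let
\[
u_x=2\sum_{y\in R_r}2^{-\|x^*-y\|}|\om_y|\,,\qquad U=\sum_xu_x\,.
\]
The legs of $G_i^*$ have at most two sites on each ring, whence
$\mu(U)\le C$. By Lemma \ref{dom} and the invariance of $Y$, the
configuration $a_i^*$ is conditionally dominated by $(\tp(Y_x+u_x))_x$. With
conditional probability $e^{-U}$, independently of $Y$, we have $E_x\ge u_x$
for all $x$ in the legs, and then $Y+u\le\hat Y$ there. Using (\ref{mon})
twice we conclude that
\[
\mu(e^{-U}H_i)\le\E\Big[e^{-U}H\big(P_{a_i}\,\big|\,
P_{a_i\vee\tp(Y+u)}\big)\Big]\le\alpha(G_i)\le C\,.
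\]
Together with $\mu(U)\le C$ this gives the tightness of $H_i$. For $H_i^*$ we
condition on the spins off $D_{r-1}$ and interchange the roles of $G_i$ and
$G_i^*$.
\end{pf}

We now express this overlap in terms of weights. Let $\rho_h$ be the density
of $\om_{R_h}$ under $\mu$, and $W_h=\rho_h/Z_{D_{h-1}}$. Both are functions
of the spins on $R_h$. By the Gibbs property,
\begin{equation}\label{dens}
\om_{D_h}\ \text{ has density }\ W_h(\om)\prod w(\om_x,\om_y)\,,
\end{equation}
with the product over all edges in $D_h$.

Let $\om$ have law $\mu$. We define a configuration $\chi$ on $R_{r+1}$ by
copying $\om_A$ to $A^*$, and filling the $20$ remaining sites with {\em
fresh\/} spins. By this we mean spins of law $\lambda$ which are independent
of each other and of everything else.

\begin{lem}{\bf(Pushing lemma)}\label{push}
$\PP\big(W_{r+1}(\chi)\ge c\,e^{-8fr}\,W_{r-1}(\om)\big)\ge c$.
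\end{lem}

\begin{pf}
Write $\eta=\om_{R_r}$ and $\tau=\om_A$. Let $M_h$ be the product of $w$ over
the edges between $R_{h-1}$ and $R_h$. By (\ref{dens}), the joint density of
these two rings is $Z_{D_{h-2}}M_hW_h$. Let $\pi$ be its value at $\om$ for
$h=r$, and $\pi^*$ its value at $(\eta,\chi)$ for $h=r+1$. Then
\[
\pi\,\pi^*=M_r(\om)\,M_{r+1}(\eta,\chi)\,\rho_r(\eta)\,\rho_{r-1}(\om)\,
\frac{W_{r+1}(\chi)}{W_{r-1}(\om)}\,.
\]
A site of $A$ and its mirror image have the same two neighbors in $R_r$. So
$M_r(\om)$ and $M_{r+1}(\eta,\chi)$ are both bounded by the same product
$K(\eta,\tau)$ of four kernels $K_{r-4}$, one for each side, in disjoint sets
of variables. Hence
\begin{equation}\label{three}
\frac{W_{r+1}(\chi)}{W_{r-1}(\om)}\ \ge\
\frac{m^*}{m}\cdot\frac{\pi^*}{m^*}\cdot V^{-2},
\qquad V=K\sqrt{\frac{\rho_r\,\rho_{r-1}}{m\,\pi}}\,,
\end{equation}
where $m$ and $m^*$ are evaluated at $(\eta,\tau)$. We estimate the three
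factors.

First, $\E(m^*/m)\le1$, and $\E\sqrt{m^*/m}\ge c$ by the mirror lemma. By the
Cauchy--Schwarz inequality there is a constant $c_0>0$ with
$\PP(m^*/m\ge c_0)\ge c_0$.

Secondly, $\pi^*/m^*$ is the conditional density under $\mu$ of the $20$
spins in $R_{r+1}\setminus A^*$, given that
$(\om_{R_r},\om_{A^*})=(\eta,\tau)$, evaluated at the fresh spins. All
partition functions are at most $1$. So this density is at least the
conditional mean of the product of $w$ over the $80$ edges at these sites. If
$(\eta,\tau)$ had law $m^*$, then Jensen's inequality, (\ref{edge}) and
Markov's inequality would show that $\pi^*/m^*<e^{-u}$ with probability at
most $C/u$. The actual law is $m$, and $m\le m^*/c_0$ on the event of
interest. Therefore
\[
\PP\big(m^*/m\ge c_0,\ \pi^*/m^*<e^{-u}\big)\le C/(c_0u)\,.
\]

Thirdly, $\E V=\int K\sqrt{\rho_r}\sqrt{\rho_{r-1}}\sqrt{\pi/m}$. We
integrate first over the spins in $R_{r-1}\setminus A$, in which $\pi/m$ is a
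probability density. With $\rho_A$ the density of $\om_A$, the
Cauchy--Schwarz inequality and Lemma \ref{free}(b) give
\[
\E V\le\int K(\eta,\tau)\sqrt{\rho_r(\eta)}\sqrt{\rho_A(\tau)}
\le\|K_{r-4}\|^4\le Ce^{4fr}.
\]
For a large constant $u$ we thus have $m^*/m\ge c_0$, $\pi^*/m^*\ge e^{-u}$
and $V\le ue^{4fr}$ simultaneously with probability at least $c_0/2$. The
lemma now follows from (\ref{three}).
\end{pf}

\section{Absence of interfaces}\label{per}

Let $\hat\mu$ be the image of $\mu$ under the translation by $(1,1)$. Here we
prove the following.

\begin{prop}{\bf(Overlap with the translate)}\label{overlap}
There is a constant $c>0$ such that
$\mu(B)\ge c\,\big(c-\hat\mu(B^c)\big)$ for every local event $B$.
\end{prop}

Fix a good diamond, and let $\om$ and $\chi$ be as in the pushing lemma. We
extend $\chi$ to a configuration $\si$ on $D_{r+1}$. Write $s_i=\om_{I_i}$.
Given $\om$ and $\chi$, and independently for $i=1,\dots,4$, we sample in turn
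\begin{itemize}
\item[--] a row $t_i$ with density $p_i(t\,|\,s_i)$;
\item[--] a row $s_i'$ with density $p_i(s\,|\,t_i)$;
\item[--] a configuration $\phi_i$ on $F_i$ with law $\mu_{F_i}^{\om^i}$,
where $\om^i$ is $\om$ with $s_i$ replaced by $s_i'$.
\end{itemize}
So we take one step from the axis into $F_i$ and one step back. Three
properties are immediate from the construction. Jointly with
$\om_{N\setminus I_i}$, both $(s_i,t_i)$ and $(s_i',t_i)$ have the law of
$(\om_{I_i},\om_{J_i})$. Given $\om_{N\setminus I_i}$ and $t_i$, the rows
$s_i$ and $s_i'$ are i.i.d. Finally, $\phi_i$ has the law of $\om_{F_i}$.

We now unfold the two steps, placing the pieces for $i=1$ as follows:
\[
\begin{array}{c|cccc}
\text{sites}&\ I_1+(1,-1)\ &\ I_1+(1,0)\ &\ I_1+(1,1)\ &\ F_1+(1,1)\\ \hline
\si&s_1&t_1&s_1'&\phi_1
\end{array}
\]
For $i=2,3,4$ we use the rotated positions. Note that the triangle
$F_1+(1,1)$ then has $s_1'$ on its horizontal leg and $s_2$ on its vertical
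leg. Except at the two end sites, its base carries the spins which $\om$ has
on the base of $F_1$. There remain $25$ sites of $D_r$: the nine with
$|x_1|,|x_2|\le1$, and the sites $(r,0)$, $(r-1,0)$, $(r-1,\pm1)$ with their
rotations. They receive fresh spins, so that $\si$ has $45$ fresh spins in
all.

The variables $\om_N$, $t_i$, $s_i'$, $\phi_i$ and the fresh spins are
precisely the spins of $\si$, together with $17$ spins of $\om_N$ which were
not used. Let $q$ be their joint density, and let
\[
\Gamma=\frac{W_{r+1}(\chi)\prod w(\si_x,\si_y)}{q}\,,
\]
with the product over all edges in $D_{r+1}$. Since $\lambda$ is a
probability measure, (\ref{dens}) shows that
\begin{equation}\label{imp}
\E\big[\Gamma\,1_B(\si)\big]\le\mu(B)\qquad
\text{for all events $B$ in $D_{r+1}$.}
\end{equation}

\begin{lem}{\bf(Unfolding lemma)}\label{unfold}
$\PP(\Gamma\ge c)\ge c$.
\end{lem}

\begin{pf}
Let $\gamma_i$ be the density of $\mu_{F_i}^{\om^i}$ at $\phi_i$, and $w_0$
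the product of $w(\si_x,\si_y)$ over the edges in $D_{r+1}$ which meet a
fresh spin. Every other edge either lies in one of the four strips formed by
$s_i,t_i,s_i'$, or meets one of the four shifted triangles. As $w\le1$,
\[
\prod w(\si_x,\si_y)\ge w_0\prod_iv(s_i)\,v(t_i)\,v(s_i')\,
w(s_i,t_i)\,w(s_i',t_i)\,Z_{F_i}(\om^i)\,\gamma_i\,.
\]
Integrating (\ref{dens}) for $h=r-1$ over the spins in the $F_i$, we also get
\[
q\le W_{r-1}(\om)\prod_iv(s_i)\,Z_{F_i}(\om)\,
p_i(t_i|s_i)\,p_i(s_i'|t_i)\,\gamma_i\,.
\]
For fixed spins in $N\setminus I_i$, regard $Z_{F_i}$ as a function of the
row $s$ on $I_i$, and put $\psi_i(s)=Z_{F_i}(s)\sqrt{v(s)/p_i(s)}$. Dividing
the two bounds and using $p_i(s|t)/p_i(t|s)=p_i(s)/p_i(t)$, we obtain
\begin{equation}\label{ratio}
\Gamma\ \ge\ e^{8fL}\,\frac{W_{r+1}(\chi)}{W_{r-1}(\om)}\cdot w_0\cdot
\prod_i\xi_i(s_i,t_i)\,\xi_i(s_i',t_i)\cdot
\prod_i\frac{\psi_i(s_i')}{\psi_i(s_i)}\,.
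\end{equation}

Since $L=r-3$, the pushing lemma shows that the first factor is at least $c$
on an event $\mathcal E$ of probability at least $c_1>0$. This event is
determined by $\om$ and $\chi$.

Next we deal with the last factor. Condition on $\om$, $\chi$ and
$t_1,\dots,t_4$. The four events $\{\psi_i(s_i')\ge\psi_i(s_i)\}$ are then
independent; let $\theta_i$ be their conditional probabilities. Because $s_i$
and $s_i'$ are i.i.d.\ given $\om_{N\setminus I_i}$ and $t_i$, we have
$\PP(\theta_i\le\varepsilon)\le\varepsilon$ for all $\varepsilon>0$. Taking
$\varepsilon=c_1/8$ we find
\[
\PP\big(\mathcal E,\ \psi_i(s_i')\ge\psi_i(s_i)\text{ for all }i\big)
\ge(c_1/8)^4\,c_1/2=:c_2\,.
\]

Finally, every spin of $\si$ has law $\lambda$ or the law of a spin under
$\mu$. So $\E|\log w_0|\le C$ by (\ref{edge}). The same bound holds for each
of the eight factors $\xi_i$, since the diamond is good. By Markov's
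inequality, the two middle factors in (\ref{ratio}) are at least $c$ outside
an event of probability $c_2/2$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{overlap}]
Take the good diamond of Lemma \ref{good}, with $n$ so large that $B$ depends
only on spins in the shifted triangle $F_1+(1,1)$. This is possible by our
choice of the range of $(z,r)$. On that triangle $\si$ has the law $\hat\mu$.
By (\ref{imp}) and the unfolding lemma,
$\mu(B)\ge c\,\PP(\Gamma\ge c,\ \si\in B)\ge c\,(c-\hat\mu(B^c))$.
\end{pf}

\begin{pf}[Proof of the first part of Theorem \ref{main}]
We can assume that $\mu\in\Gex$. If $\hat\mu\ne\mu$, the two measures are
mutually singular. Then there are local events $B$ for which $\mu(B)$ and
$\hat\mu(B^c)$ are both arbitrarily small, contradicting Proposition
\ref{overlap}. So $\mu$ is invariant under translation by $(1,1)$. Applying
this to the reflection of $\mu$ in the horizontal axis gives invariance under
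$(1,-1)$. These two vectors generate all even translations.
\end{pf}

\section{Ordering and counting the phases}\label{count}

From now on $k=1$, and we exclude the trivial case that $\lambda$ is a point
mass. Since all Gibbs measures are periodic, percolation methods become
available. We use two known results on planar percolation processes which are
invariant under a lattice of periods. By Burton and Keane \cite{BK}, finite
energy implies that there is at most one infinite cluster. By Sheffield
\cite{She} (see Theorem 1.5 of \cite{DRT}), a bond process with positive
correlations cannot almost surely have both a unique infinite cluster and a
unique infinite dual cluster.

\begin{lem}{\bf(Circuit lemma)}\label{circ}
Consider a site percolation on $\Z^2$ which is ergodic under $2\Z^2$ and has
finite energy and positive correlations. Either there is almost surely no
infinite open cluster, or almost surely each finite set is surrounded by an
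open circuit.
\end{lem}

\begin{pf}
Call an edge open if both endpoints are open. The infinite dual clusters
correspond to the infinite clusters of closed sites, with diagonal neighbors
counted as adjacent. By \cite{BK} there is at most one infinite cluster of
either kind. By ergodicity and Sheffield's theorem, one of the two kinds is
almost surely absent. In the absence of infinite dual clusters, each finite
set is surrounded by an open circuit.
\end{pf}

\begin{pf}[Proof of the second part of Theorem \ref{main}]
Let $\mu,\mu'\in\Gex$. They are periodic and tail trivial, hence mixing, so
that $\mu\otimes\mu'$ is ergodic under $2\Z^2$. Call $x$ open if
$\om_x>\om'_x$. This process has finite energy. It has positive correlations
because it is increasing in $\om$ and decreasing in $\om'$. By the circuit
lemma, one of the sets $\{\om>\om'\}$ and $\{\om<\om'\}$ almost surely has no
infinite cluster. Suppose it is the first.

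We conclude as in \cite{Aiz,GH}. For a large square $V$ let $\La$ be the
largest subset of $V$ with $\om\le\om'$ on $\partial\La$. It exists because
this property is stable under unions, and $\{\La=\La_0\}$ depends only on the
spins off $\La_0$. Given $\La$ and the spins outside, the two layers thus
have the laws $\mu_\La^\om\preceq\mu_\La^{\om'}$. As $V\uparrow\Z^2$, the set
$\La$ contains any given finite set with probability tending to $1$. Hence
$\mu\preceq\mu'$, and $\Gex$ is totally ordered.

In particular, $\mu$ is comparable with its image $g\mu$ under any
automorphism $g$, say $\mu\preceq g\mu$. Since $g^8$ is an even translation,
we get $\mu\preceq g\mu\preceq\dots\preceq g^8\mu=\mu$.
\end{pf}

It remains to deduce (a) and (b) of the theorem in the introduction.

\begin{cor}{\bf(The $\varphi^4$ model)}
For all $g>0$, $b\in\R$ and $\beta>0$, every tempered Gibbs measure of the
$\varphi^4$ model on $\Z^2$ is a mixture of the plus and the minus phase.
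\end{cor}

\begin{pf}
The main theorem of \cite{GPPS} states this for every translation invariant
Gibbs measure under which the averages of $\om_x^2$ over centered balls are
almost surely bounded. Each $\mu\in\G$ is translation invariant by Theorem
\ref{main}. It has the second property by Lemma \ref{dom} and the ergodic
theorem.
\end{pf}

Bounded averages, which is the notion of temperedness in \cite{GPPS}, imply
subexponential growth. So this settles the problem as it is posed there.

\begin{cor}{\bf(Three spin values)}\label{3}
Let $S=\{-1,0,1\}$, and suppose that $w$ and $\lambda$ are invariant under
the spin flip and that $\lambda$ has full support. Then there are at most
three extremal Gibbs measures.
\end{cor}

\begin{pf}
Let $\mu\in\Gex$ be different from the maximal and minimal phases $\mu^\pm$.
If $\{\om=1\}$ percolated, then by the circuit lemma each finite set would be
surrounded by a circuit of $1$'s. Conditioning on the largest subset of a
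square with $\om=1$ on its boundary would give $\mu=\mu^+$. So $\{\om=1\}$
does not percolate. We can therefore condition on the largest subset $\La$ of
a square with $\om\le0$ on $\partial\La$, which contains the origin with
probability tending to $1$. With boundary condition $0$ the mean spin
vanishes by symmetry, so $\mu(\om_0)\le0$. In the same way $\mu(\om_0)\ge0$.
Any two such measures are translation invariant, stochastically ordered and
have the same mean spin. Hence they coincide.
\end{pf}

The bound is attained on the low-temperature part of the transition line of
the Blume--Capel model; see Chapter 7 of \cite{FV}.

\section{Extensions}\label{ext}

For $k\ge2$, Theorem \ref{main} applies for instance to finitely many
ferromagnetically coupled layers, each with its own single-spin potential and
external field. In this generality the restriction to even translations is
necessary. Indeed, for $S=\{-1,1\}^2$ and
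$w(a,b)=e^{\beta(a_1b_2+a_2b_1-2)}$ the model splits into two independent
Ising models which are interchanged by odd translations. For large $\beta$
they can be put into opposite phases.

The positivity of $w$ can be replaced by the existence of a vacuum state. The
main example is the {\em Widom--Rowlinson lattice gas}. Here $S=\{-1,0,1\}$
and $w(a,b)=1_{\{ab\ne-1\}}$, and $\lambda(\pm1)/\lambda(0)$ are the
activities of the two species.

\begin{thm}\label{hard}
Let $S$ be finite, and let $\lambda$ and $w:S^2\to[0,1]$ satisfy {\rm(H1)}
and {\rm(H2)}. Suppose that $\lambda$ has full support and that
$w(o,\cdot)\equiv1$ for some $o\in S$. Then every Gibbs measure is invariant
under even translations. For the Widom--Rowlinson gas every Gibbs measure is
invariant under all automorphisms of $\Z^2$, and for equal activities at most
three of them are extremal.
\end{thm}

For large equal activities, the horizontally invariant Gibbs measures of this
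gas are mixtures of the plus and the minus phase \cite{HT}. By Theorem
\ref{hard} the same is then true of all Gibbs measures.

Our proof uses the reflections in the diagonals as well as those in the axes.
It therefore does not cover different horizontal and vertical couplings. We
also do not know whether the mirror lemma holds without (H2). If it does,
Sections \ref{rows}--\ref{per} give periodicity for all models satisfying
(H1) and (H3).

\section{Appendix}

\begin{pf}[Proof of Theorem \ref{hard}]
We go through the places where (H3) or the positivity of $w$ was used. Lemma
\ref{dom} is no longer needed.

(1) {\em Partition functions.} Replacing a spin by $o$ decreases no weight.
So all partition functions are positive. Moreover, restricting an integrated
spin to the value $o$ reduces a partition function at most by the factor
$\lambda(o)$. Consequently, deleting an edge with an integrated endpoint
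changes a partition function by a bounded factor. This replaces Jensen's
inequality in the proof of Lemma \ref{free}.

(2) {\em Good diamonds.} Let $P_a$ now be the density of the diagonal row
without its two end sites, and let $\hat\om=\max S$ on the legs. For a value
$\tau$ of this shortened row, let $M(\tau)$ be the weight of the edges
joining it to the base. By (1), $P_a(\tau)$ agrees up to a bounded factor
with $M(\tau)Z_{\De'}/Z_\De$, whatever spins are put on the two end sites.
Hence
\[
\alpha(\De)=\Theta(\De)-\Theta(\De')+O(1)\,,\quad\text{where now}\quad
\Theta(\De)=\mu\big(\log Z_\De(\hat\om)-\log Z_\De(\om)\big)\,.
\]
Again by (1), $|\Theta(\De)|\le C\ell$ for a triangle of size $\ell$. This
replaces Step 1 in the proof of Lemma \ref{good}. Step 2 is unchanged.

(3) {\em The mirror lemma.} All $P_a$ have the same support $\{M>0\}$, which
is stable under $\vee$ and $\wedge$. So (\ref{tri}) remains valid. We apply
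it with $b\equiv\max S$. Since $A$ and $A^*$ consist of shortened rows,
Jensen's inequality gives directly
$\Aff(m,m^*)\ge\exp(-\frac12\sum_i[\alpha(G_i)+\alpha(G_i^*)])$.

(4) {\em Pushing and unfolding.} We give all fresh spins the value $o$. Then
$\pi^*\ge m^*$ and $w_0=1$, while $q$ acquires the factor
$\lambda(o)^{-45}$. All denominators are almost surely positive on the events
considered. The integrals expressing $\mu(\xi_i)$ and $\E V$ are now
restricted to the support of the underlying law, which preserves their upper
bounds. This proves the first assertion.

(5) {\em Finite energy.} For the Widom--Rowlinson gas, Section \ref{count}
applies once we know that the processes $\{\om>\om'\}$ and $\{\om=1\}$ have
finite energy. To close a site $x$, put $(\om_x,\om_x')=(0,0)$. To open it,
put $(\om_x,\om_x')=(1,0)$, and put $(\om_y,\om_y')=(0,0)$ at each neighbor
$y$ with $\om_y=-1$. These local changes respect the hard-core constraint, so
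they map events of positive probability to events of positive probability. In
either process they alter the state of no site other than $x$.
\end{pf}

\end{document}
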